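\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\lf}{\mathfrak{l}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\sll}{\mathfrak{sl}}
\newcommand{\hg}{\widehat{\mathfrak{g}}}
\newcommand{\hb}{\widehat{\mathfrak{b}}}
\newcommand{\hn}{\widehat{\mathfrak{n}}}
\newcommand{\FT}{\mathrm{FT}_p}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\II}{\mathbb{I}}
\newcommand{\cA}{\mathcal{A}}
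\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\wt}{\operatorname{wt}}

\title{Affine Feigin--Tipunin algebras and Springer fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the highest weight representation theory of the affine Feigin--Tipunin algebra $\FT(\g)$, an extension of $V^k(\g)$ at $k=-h^\vee+1/p$, for every simple Lie algebra $\g$ and every $p$ divisible by the lacity. For each element $g$ of the adjoint group, the category $\cO$ of $g$-twisted modules is a finite direct sum of copies of the module category of a fiber of the noncommutative Springer resolution. Its simple objects are counted by the cohomology of the variety of Borel subgroups containing $g$. For $g=1$, every block is equivalent to the principal block of the small quantum group, and we list all the simple modules with their decompositions.
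\end{abstract}

\maketitle

\section{Introduction}

A basic aim of the theory of vertex operator algebras (VOAs) is to describe their module categories in terms of finite-dimensional Lie theory. The model is the theorem of Kazhdan and Lusztig \cite{KL}, which relates the affine vertex algebra $V^k(\g)$ to Lusztig's quantum group. The logarithmic Kazhdan--Lusztig correspondence asks for VOAs which are related in the same way to small quantum groups. For $\sll_2$ the answer is the triplet algebra \cite{FGST,GN}. In higher rank, Feigin and Tipunin \cite{FT} proposed the global sections of a bundle of lattice vertex algebras over the flag variety, see also \cite{Su}.

These algebras extend principal $W$-algebras, and one may apply the same construction before the BRST reduction. The result is an extension $\FT(\g)$ of $V^k(\g)$. Creutzig, Nakatsuka and Sugimoto \cite{CNS} studied it for $\g=\sll_2$, following \cite{ACGY}. They proved that it is quasi-lisse and constructed families of simple modules. They also proposed to understand the representation categories of the affine algebras by geometric representation theory, first as abelian categories.

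A related proposal is due to Feigin and Lentner \cite{FL}. The group $G$ acts on a Feigin--Tipunin algebra by automorphisms, so there is a category of twisted modules for each $g\in G$. For the principal $W$-algebra version, they conjecture that these categories are the fibers of a quantum group with big center, and they verify this for $p=1$ and for $(\g,p)=(\sll_2,2)$.

In this paper we carry out the proposal of \cite{CNS} for category $\cO$, in all types and in all twisted sectors. The answer is given by the noncommutative Springer resolution of Bezrukavnikov and Mirkovi\'c \cite{BM}.

\subsection{Main results}
Let $\g$ be a simple Lie algebra with adjoint group $G$, roots $\Phi$, root lattice $Q$ and Weyl group $W$. Let $p$ be a positive multiple of the lacity and $k=-h^\vee+1/p$. The affine Feigin--Tipunin algebra is
\[
\FT(\g)=H^0\bigl(G\times_B(\beta\gamma^{\otimes|\Phi_+|}\otimes V_{\sqrt pQ})\bigr).
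\]
The group $G$ acts on it with fixed points $V^k(\g)$. For $g\in G$, let $\cO_g$ be the category of $g$-twisted $\FT(\g)$-modules \cite{Hu,Ba} on which the Iwahori subalgebra $\hb\subset\hg$ acts locally finitely. We do not require $L_0$ or the Cartan subalgebra $\h$ to act semisimply. Set
\[
\Lambda=\{\lambda\in\h^*\mid p(\lambda,Q)\subset\Z\},\qquad n_p=|\Lambda/Q|=\det\bigl(p(\alpha_i,\alpha_j)\bigr).
\]
Write the Jordan decomposition as $g=s\exp(2\pi i e)$, and let $H=Z_G(s)^\circ$, with Lie algebra $\lf$ and Weyl group $W_H$. The noncommutative Springer resolution $A_H$ is a finite $\C[\lf]$-algebra (\S\ref{sec:BM}). Let $A_{H,e}$ be its fiber at $e$, and $\mathcal B^g$ the variety of Borel subgroups of $G$ containing $g$.

\begin{thmA}[Theorem \ref{thm:A}]
For every $g\in G$, the category $\cO_g$ is equivalent to the direct sum of $n_p[W:W_H]$ copies of $\Mod(A_{H,e})$. Hence its finitely generated objects have finite length, it has enough projectives, and it has exactly $n_p\dim H^\bullet(\mathcal B^g)$ simple objects.
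\end{thmA}

The untwisted case is a logarithmic Kazhdan--Lusztig correspondence at the level of abelian categories.

\begin{thmB}[Theorem \ref{thm:B}]
The category $\cO_1$ is the direct sum of $n_p$ blocks, indexed by $\Lambda/Q$. Each of them is equivalent to the principal block of the small quantum group $u_q(\g)$, where the order of $q$ is any prime greater than the Coxeter number.
\end{thmB}

Thus no singular block occurs, even for $p=1$. To list the simple modules, fix a small $\varepsilon>0$. Every $\lambda\in\Lambda$ has a unique expression
\begin{equation}\label{eq:box}
\lambda+(1-\varepsilon)\rho=w_\lambda(\nu_\lambda+\beta_\lambda),\qquad w_\lambda\in W,\quad \nu_\lambda\in P_+,\quad 0<(\beta_\lambda,\alpha_i^\vee)<1 .
\end{equation}
We write $L(\nu)$ and $L_k(\lambda)$ for the simple highest weight modules of $\g$ and $\hg$, and $\widetilde G$ for the simply connected cover of $G$.

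\begin{thmC}[Theorem \ref{thm:C}]
For each $\lambda\in\Lambda$, exactly one simple object $\cX(\lambda)$ of $\cO_1$ contains $L_k(\lambda)$, and there are no other simple objects. As a $(\widetilde G,V^k(\g))$-bimodule,
\[
\cX(\lambda)\simeq\bigoplus_{\nu\in P_+\cap(\nu_\lambda+Q)}L(\nu)\otimes L_k\bigl(\lambda+w_\lambda(\nu-\nu_\lambda)\bigr).
\]
\end{thmC}

The characters of all the simple objects of $\cO_1$ then follow from \cite{KT}. For $\sll_2$ we obtain the $4p$ modules $\cX^\pm_{r,s}$ of \cite{CNS}, so that list is complete in category $\cO$.

The proof treats all twisted sectors together. We deform highest weights over $R=\C[\![\h]\!]$ and induce projective $\hg$-modules to multivalued $\FT(\g)$-modules. Their monodromy makes the resulting category linear over $\C[\lf]$. We then isolate four properties of this category which determine it uniquely, and check that $A_H$ has the same four properties.

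The closest earlier result concerns the critical level. There, Bezrukavnikov and Lin \cite{BL}, building on Frenkel and Gaitsgory \cite{FG}, describe Iwahori-integrable modules with fixed central character by quotients of $A_G$. Coherent descriptions of quantum category $\cO$ are due to Situ \cite{Si} and Losev \cite{Lo}. We borrow several ideas. The use of a $\mathrm{Rep}(G)$-action together with monodromy comes from \cite{AB}. The relation between twisted modules and equivariantization is modelled on \cite{Mc}. Comparing deformed categories in codimension one goes back to \cite{AJS,Fi}, see also \cite{Lo,MR}. The new points are the induction functor for modules outside any known vertex tensor category, and the identification of its monodromy with the $\C[\lf]$-algebra structure of $A_H$.

\subsection{Outlook}
Our equivalences are equivalences of abelian categories. We make no claim about tensor products, and we do not prove the conjecture of Semikhatov and Tipunin on weight modules \cite[\S9]{CNS}. The algebras $A_{H,e}$ are the expected models of the regular blocks of the De Concini--Kac quantum group \cite[\S1.7]{BM}, so Theorem A is an affine counterpart of the conjecture of \cite{FL}. It is natural to expect that the BRST reduction produces the singular blocks and leads to that conjecture itself.

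\subsection*{Organization of the paper}
In \S\ref{sec:FT}, we define $\FT(\g)$ and decompose it. In \S\ref{sec:ind}, we construct induced modules and their monodromy. In \S\ref{sec:covers}, we prove the uniqueness theorem. In \S\ref{sec:two}, we verify its hypotheses on both sides. In \S\ref{sec:main}, we prove Theorems A, B and C.

\section{Extension of affine vertex algebras}\label{sec:FT}

\subsection{Equivariant VOA bundles}
We identify $\h$ with $\h^*$ by the form for which long roots have square length $2$. Let $T\subset G$ be the maximal torus, so that $Q$ is its character lattice. Let $P$ be the weight lattice and $P_+$ the set of dominant weights. The assumption on $p$ says that $\sqrt pQ$ is even, and it implies $P\subset\Lambda$. We write $\hn_\pm$ for the triangular parts of $\hg$, so $\hb=\h\oplus\hn_+$.

Let $\WW_\lambda=\beta\gamma^{\otimes|\Phi_+|}\otimes\pi_\lambda$ be the Wakimoto module of highest weight $\lambda$ and level $k$ \cite[Ch.~6]{F}. It has the character of the Verma module. Its top space is the dual Verma module of $\g$, of conformal weight
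\[
d_\lambda=\tfrac p2(\lambda,\lambda+2\rho).
\]
The sum $\WW=\bigoplus_{\mu\in Q}\WW_\mu=\beta\gamma^{\otimes|\Phi_+|}\otimes V_{\sqrt pQ}$ is a simple vertex algebra, and $V^k(\g)\subset\WW_0$ is a conformal embedding. Let $T$ act on $\WW_\mu$ by $\mu$. Let $e_i^R$ be the currents generating the right action of $\mathfrak n(\!(t)\!)$ on the $\beta\gamma$-system. The screening operator $S_i$ is the zero mode of $\sigma_i=e_i^R\otimes e^{-\alpha_i}\in\WW_{-\alpha_i}$, and it commutes with $\hg$ \cite[Ch.~7]{F}.

\begin{lemma}
The $T$-action and the assignment $f_i\mapsto S_i$ define a rational action of the lower Borel subgroup $B$ on $\WW$ by automorphisms.
\end{lemma}
\begin{proof}
Set $\gamma=(1-a_{ij})\alpha_i+\alpha_j$ for $i\ne j$. Then $(\ad S_i)^{1-a_{ij}}S_j$ is the zero mode of $S_i^{1-a_{ij}}\sigma_j$. This vector has conformal weight $1$ and lies in $U_\gamma\otimes\pi_{-\gamma}$, where $U_\gamma$ is the part of weight $\gamma$ in the current algebra generated by the $e_i^R$. Since $-\gamma=s_is_j\rho-\rho$, we have $d_{-\gamma}=0$. Since $\gamma$ is not a root, $U_\gamma$ starts in conformal weight at least $2$. Hence the vector vanishes and the Serre relations hold. The action is locally nilpotent because $S_i$ preserves conformal weights and $d_\mu\to\infty$.
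\end{proof}

We set $V=\FT(\g)=H^0(G\times_B\WW)$. By Frobenius reciprocity,
\[
V=\bigoplus_{\nu\in P_+\cap Q}L(\nu)\otimes V_\nu,\qquad
V_\nu=\Hom_B(L(\nu),\WW)=\bigcap_i\Ker S_i^{(\nu,\alpha_i^\vee)+1}\big|_{\WW_\nu}.
\]
The group $G$ acts on the factors $L(\nu)$, and $\hg$ acts on the factors $V_\nu$.

\subsection{Multivalued modules}
Let $R$ be the completed local ring of $\h$ at $0$, with maximal ideal $\m$ and fraction field $K$. Let $x_0\in\h\otimes R$ be the tautological point and $\tau=x_0/p$. For a prime $\q\subset R$ with residue field $k(\q)$, we write $M(\q)=M\otimes_Rk(\q)$. The letter $\p$ always denotes a prime of height one.

Let $R\langle\log z\rangle$ be the $\m$-adic completion of $R[\log z]$. For an $R$-module $M$, let $M\{z\}$ consist of finite sums of series $\sum_{n\ge0}z^{c+n}m_n$ with $c\in\C$ and $m_n\in M\otimes_RR\langle\log z\rangle$. Define $M\{z_1,z_2\}$ similarly. These functors are exact, and a series is determined by its coefficients in $M$.

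A \emph{multivalued module} over a conformal vertex algebra $U$ is an $R$-module $M$ with $R$-linear maps $Y(a,z)\colon M\to M\{z\}$, linear in $a\in U$, such that $Y(\mathbf 1,z)=\mathrm{id}$ and the following holds. For $a,b\in U$ and $n\gg0$, the series $F=(z_1-z_2)^nY(a,z_1)Y(b,z_2)m$ lies in $M\{z_1,z_2\}$ and satisfies
\begin{equation}\label{eq:assoc}
\begin{split}
F&=(z_1-z_2)^nY(b,z_2)Y(a,z_1)m,\\
F|_{z_1=z_2+\zeta}&=\zeta^nY(Y(a,\zeta)b,z_2)m .
\end{split}
\end{equation}
The usual derivative, commutator and normally ordered product formulas follow, the last two whenever one of the fields is single-valued.

Let $\mathsf M_s$ multiply $z^c$ by $e^{2\pi ic}$, and let $\mathsf M_n=\partial/\partial\log z$. If $R$ acts through $\C$ and
\begin{equation}\label{eq:twisted}
\mathsf M_sY(a,z)=Y(sa,z),\qquad \mathsf M_nY(a,z)=Y(ea,z),
\end{equation}
then we recover the definition of a module twisted by $g=s\exp(2\pi ie)$ \cite{Ba}.

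For a coset $\Xi=\lambda_0+Q\subset\h$, the lattice vertex operators make
\[
\WW^\Xi=\bigoplus_{\mu\in Q}\WW_{\lambda_0+\mu+\tau}
\]
a multivalued $\WW$-module. We let $T$ act on its summands by $\mu$. It satisfies \eqref{eq:twisted} with $(s,e)$ replaced by $(s_\Xi,x_0)$, where $s_\Xi\in T$ is defined by $\mu(s_\Xi)=e^{2\pi ip(\mu,\lambda_0)}$.

Part (2) of the next lemma is a version of a lemma of Dong and Mason \cite{DM}.

\begin{lemma}\label{lem:indep}
Let $M$ be a multivalued $U$-module.\\
\textup{(1)} For a subset $X\subset M$, the $R$-span of the coefficients of $Y(a,z)m$ $(a\in U,\ m\in X)$ is a submodule.\\
\textup{(2)} Suppose that $U$ is simple of countable dimension. If $a_1,\dots,a_r\in U$ are linearly independent and $\sum_jY(a_j,z)m_j=0$, then all $m_j=0$.
\end{lemma}
\begin{proof}
(1) The substitution $z_1=z_2+\zeta$ is injective on $M'\{z_1,z_2\}$ for every $R$-module $M'$. Indeed, a homogeneous component of a series involves only a finitely generated submodule. Modulo a power of $\m$ it is polynomial in the logarithms, and the functions $t^c(\log t)^j$ of $t=1+\zeta/z_2$ are linearly independent. Krull's intersection theorem gives the claim. Now apply it to \eqref{eq:assoc}, with $M'$ the quotient of $M$ by the span.

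(2) By \eqref{eq:assoc}, the tuples $(b_j)\in U^r$ with $\sum_jY(b_j,z)m_j=0$ form a $U$-submodule. It contains $(a_j)$, so it equals $U^r$ by the density theorem. Take $(b_j)=(0,\dots,\mathbf 1,\dots,0)$.
\end{proof}

\subsection{Decomposition}
We need the following extension to higher rank of \cite[Corollary 6.7]{CNS}.

\begin{proposition}\label{prop:V}
Restriction to the fiber at the identity embeds $V$ into $\WW$. The vertex algebra $V$ is simple, $V_\nu\simeq L_k(\nu)$, and $V^G=V^k(\g)$.
\end{proposition}
\begin{proof}
Let $\mu\in Q$ with $n=(\mu,\alpha_i^\vee)\ge0$. By semi-infinite parabolic induction \cite[\S\S6.3, 7.3]{F}, $\WW_\mu$ is the tensor product of a $\beta\gamma$-system, a Fock module, and the Wakimoto module of $\sll_2$ of highest weight $n$ and level $-2+1/p_i$, where $p_i=p(\alpha_i,\alpha_i)/2\in\Z$. The operator $S_i$ is the screening operator of the last factor. The element $f_i\in\hg$ acts as the sum of its action on the last factor and a locally nilpotent operator on the first. By \cite[Theorem 6.1, Corollary 6.7]{CNS}, the kernel of $S_i^{n+1}$ in the last factor is the Weyl module, and $S_i^n$ is injective on it. Hence, on $\Ker S_i^{n+1}|_{\WW_\mu}$, the element $f_i$ is locally nilpotent and $S_i^n$ is injective.

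It follows that $V_\nu$ is $\g$-integrable and contains the highest weight vector $|\nu\rangle$. It also follows, by moving along a reduced word for the longest element of $W$, that a nonzero $B$-homomorphism $L(\nu)\to\WW$ does not kill the lowest weight vector. The kernel of $V\to\WW$ is $B$-stable and therefore zero.

Next we claim that, for $\nu'\in P_+$ with Weyl module $\mathbb V^k(\nu')$,
\begin{equation}\label{eq:bound}
\dim\Hom_{\hg}(\mathbb V^k(\nu'),\WW_\mu)\le\dim L(\nu')_\mu .
\end{equation}
Take $\lambda\in\h$ so generic that all $\WW_{\lambda+\mu}$ are simple. To a homomorphism $\phi$ attach the functional $v\mapsto\langle\lambda+\mu|Y(\phi(v),1)|\lambda\rangle$ on the $\mu$-weight space of the top $L(\nu')$. Suppose that it vanishes. The relation $[J_n,Y(\phi(v),z)]=z^nY(\phi(Jv),z)$ for $J\in\g$ then shows that all matrix coefficients of $Y(\phi(v),z)\colon\WW_\lambda\to\WW_{\lambda+\mu}\{z\}$ vanish. So $\phi=0$ by Lemma \ref{lem:indep} (2), which proves \eqref{eq:bound}. The singular vectors $L(\nu')_\mu\otimes|\nu'\rangle\subset V$ already attain this bound. Hence $|\nu\rangle$ is the only singular vector of $V_\nu$ up to scalar.

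By integrability, the conformal weight spaces of $V$ are finite-dimensional and the one of weight zero is $\C\mathbf 1$. A $\g$-invariant vector of conformal weight one is killed by $\g[t]$, hence by $L_0$, and so vanishes. Thus $L_1$ kills the weight one space. By \cite{Li}, $V$ has a unique invariant form with $(\mathbf 1,\mathbf 1)=1$, and its radical $I$ is the maximal ideal.

Suppose $I\neq0$. Since $I$ is $G$-stable, it contains some $L(\nu)\otimes v\ne0$. Take dual bases $u_j$ of $L(\nu)$ and $u^j$ of $L(\nu^*)=L(\nu)^*$. Then $\sum_jY(u^j\otimes|\nu^*\rangle,z)(u_j\otimes v)$ is nonzero by Lemma \ref{lem:indep} (2) for $\WW$, and its coefficients lie in $I^G$. So $I^G$ contains a singular vector, namely $\mathbf 1$, a contradiction. Hence $V$ is simple and $V_\nu$ is contragredient to $V_{\nu^*}$. Every nonzero submodule of $V_{\nu^*}$ meets the top space, so $V_\nu$ is generated by its top space $L(\nu)$. Therefore $V_\nu$ is simple. In particular $V_0=V^k(\g)$.
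\end{proof}

\section{Induced modules}\label{sec:ind}

\subsection{Deformed category $\cO$}
Fix $\Xi\in\h/Q$ and set $\Phi_\Xi=\{\alpha\in\Phi\mid\alpha(s_\Xi)=1\}$. Fix $\varepsilon$ with $0<\varepsilon(\rho,\alpha)<1/p$ for all $\alpha\in\Phi_+$. For $\alpha\in\Phi_\Xi$ and $\lambda\in\Xi$, the number $(\lambda+(1-\varepsilon)\rho,\alpha^\vee)$ is real and not an integer. So we may choose $\lambda_0\in\Xi$ such that
\[
\eta=\operatorname{Re}\lambda_0+(1-\varepsilon)\rho\quad\text{satisfies}\quad 0<|(\eta,\alpha^\vee)|<1\quad(\alpha\in\Phi_\Xi).
\]
Let $\prec$ be the partial order on $Q$ generated by
\begin{equation}\label{eq:order}
\nu\prec\mu\quad\text{if }\ \mu-\nu\in\Z\alpha\text{ for some }\alpha\in\Phi_\Xi\ \text{ and }\ |\nu-\eta|<|\mu-\eta|.
\end{equation}
Each element has finitely many predecessors, and $0$ is minimal.

Let $M_\mu$ be the Verma module over $\hg\otimes R$ of highest weight $\lambda_0-\mu+\tau$. We grade it by weight and degree, placing the generator in bidegree $(\lambda_0-\mu,d_{\lambda_0-\mu})$. Let $\cO^\Xi$ be the category of bigraded $\hg\otimes R$-modules whose finitely generated submodules have finite filtrations by quotients of the $M_\mu$. It is a sum of blocks of the deformed category $\cO$ of \cite{Fi}, namely the part where $L_0$ minus the degree is topologically nilpotent. Since $\operatorname{Re}d_\lambda$ is a positive definite quadratic function on $\Xi$, the principal grading of every object is bounded on one side. So an object is generated over $U(\hn_-)\otimes R$ by any homogeneous lifts of generators of its $\hn_-$-coinvariants.

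The Kac--Kazhdan equation \cite{KK} for the weight $\lambda\in\Xi$ and the root $\alpha+n\delta$ reads $(\lambda+\rho,\alpha)+n/p=m(\alpha,\alpha)/2$, with $m\ge1$. It has a solution $n\in\Z$ exactly when $\alpha\in\Phi_\Xi$. In that case, with $\xi=\operatorname{Re}\lambda+(1-\varepsilon)\rho$,
\[
|\xi-m\alpha|^2-|\xi|^2=2m\bigl(n/p+\varepsilon(\rho,\alpha)\bigr),
\]
which is positive exactly when $\alpha+n\delta$ is a positive root. Therefore \cite{KK} and BGG reciprocity \cite[\S2]{Fi} give the following.
\begin{enumerate}
\item[(O1)] $\cO^\Xi$ has projective generators $P_\mu\twoheadrightarrow M_\mu$ whose kernels have finite filtrations by $M_\nu$ with $\nu\prec\mu$. The modules $\Hom(P_\mu,M_\nu)$ are free of finite rank over $R$.
\item[(O2)] Call a prime $\q$ \emph{regular} if it contains no $\alpha(x_0)$ with $\alpha\in\Phi_\Xi$. If $\q$ is regular, all $M_\mu(\q)$ are simple. Hence, over $R_\q$, Verma modules agree with Wakimoto modules and Verma flags split. If $\p=(\alpha(x_0))$ with $\alpha\in\Phi_\Xi$, then $M_0(\p)$ is not simple.
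\end{enumerate}

\subsection{Induction}
Let $\cD^\Xi$ be the abelian category of objects of $\cO^\Xi$ with a multivalued $V$-module structure which extends the $\hg$-action and is homogeneous. The last condition means that the coefficient of $z^c$ in $Y(a,z)$ raises the degree by $c$ plus the conformal weight of $a$.

Let $N\in\cO^\Xi$ have a finite Verma flag and let $\q$ be regular. By (O2), $N_\q=(E\otimes\WW^\Xi_\q)^T$ for a $Q$-graded free $R_\q$-module $E$. For $N=M_\mu$, the module $E$ has rank one and weight $\mu$. Set
\[
\II_\q(N)=\{f\colon G\to E\otimes\WW_\q^\Xi\ \text{regular}\mid f(yt)=t^{-1}f(y),\ t\in T\}.
\]
It is a $G$-equivariant object of $\cD^\Xi$ by
\[
(Y(a,z)f)(y)=Y(y^{-1}a,z)f(y),
\]
where we use $V\subset\WW$. Its $G$-invariants are $N_\q$. Write $\II(N)$ for the case $\q=0$, and let $\Ind N\subset\II(N)$ be the submodule generated by $N$. It is $G$-stable, so $\Ind N=\bigoplus_\nu L(\nu)\otimes F_\nu(N)$.

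For $M\in\cD^\Xi$ and a $\hg$-homomorphism $j\colon N\to M$, let $\mathcal F_\nu(j)\subset\Hom_\C(L(\nu),M)$ be the $R$-span of the coefficients of
\[
\mathcal Y(v,z)m=\bigl(u\mapsto Y(u\otimes v,z)j(m)\bigr),\qquad v\in V_\nu,\ m\in N .
\]
By Lemma \ref{lem:indep} (1), the submodule generated by $j(N)$ is the image of $\bigoplus_\nu L(\nu)\otimes\mathcal F_\nu(j)$. In particular $F_0(N)=N$.

\begin{lemma}\label{lem:gen}
If $N$ has a Verma flag of length $r$, then $\mathcal F_\nu(j)$ is a $\hg$-submodule, generated over $U(\hn_-)\otimes R$ by $r\dim L(\nu)$ homogeneous elements.
\end{lemma}
\begin{proof}
Let $\mathcal F$ be the span of the coefficients $v_{[c]}m$ of $z^c(\log z)^0$ in $\mathcal Y(v,z)m$, for $v$ in the top space $L(\nu)$ of $V_\nu$. It is $\hg$-stable since $[J_n,\mathcal Y(v,z)]=z^n\mathcal Y(Jv,z)$. So it is stable under $\vartheta=L_0-\deg$. The relation $\mathsf M_n\mathcal Y(v,z)=[\vartheta,\mathcal Y(v,z)]$ shows that $\mathcal F$ contains the logarithmic coefficients. Since $V_\nu$ is generated by its top space, the normally ordered product formula gives $\mathcal F=\mathcal F_\nu(j)$.

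By the Sugawara formula, $L_0$ acts on the part of weight $\lambda$ of $\mathcal F/\hn_-\mathcal F$ by the scalar $d_{\lambda+\tau}$. So this part is concentrated in degree $d_\lambda$. Hence
\[
L(\nu)\otimes N\to\mathcal F/\hn_-\mathcal F,\qquad v\otimes m\mapsto\sum_c v_{[c]}m,
\]
is well defined and surjective. Let $\hn_-$ act on $L(\nu)$ by evaluation at $t=1$. The commutation relation shows that the map factors through $(L(\nu)\otimes N)_{\hn_-}$. As $N$ is free of rank $r$ over $U(\hn_-)\otimes R$, these coinvariants are spanned by $r\dim L(\nu)$ weight vectors.
\end{proof}

\begin{proposition}\label{prop:ind}
Let $N\in\cO^\Xi$ have a finite Verma flag.\\
\textup{(1)} $(\Ind N)_\q=\II_\q(N)$ for every regular $\q$.\\
\textup{(2)} Each $F_\nu(N)$ has a finite Verma flag.\\
\textup{(3)} $\Hom_V(\Ind N,M)=\Hom_{\hg}(N,M)$ for every $M\in\cD^\Xi$.\\
In particular, the $\Ind P_\mu$ are finitely generated projective generators of $\cD^\Xi$.
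\end{proposition}
\begin{proof}
(1) We may assume $N_\q=\WW_{\lambda+\tau}$. The multiplicity space of $L(\nu)$ in $\II_\q(N)$ is $\bigoplus_\mu L(\nu)_\mu^*\otimes\WW_{\lambda+\mu+\tau}$. By Nakayama's lemma, it suffices to show that $F_\nu(N)$ spans it over $k(\q)$. There the Wakimoto modules are absolutely simple and pairwise non-isomorphic. So a proper submodule is annihilated by some nonzero $u\in L(\nu)_\mu\otimes k(\q)$. This would give $Y(u\otimes v,z)\WW_{\lambda+\tau}(\q)=0$ for all $v\in V_\nu$, contrary to Lemma \ref{lem:indep} (2).

(2), (3) Given $f\colon N\to M$, let $j=(\mathrm{incl},f)\colon N\to\II(N)\oplus M$. By Lemma \ref{lem:gen} we have graded surjections
\[
(U(\hn_-)\otimes R)^{r\dim L(\nu)}\twoheadrightarrow\mathcal F_\nu(j)\twoheadrightarrow F_\nu(N).
\]
By (1), $F_\nu(N)\otimes K$ is a sum of exactly $r\dim L(\nu)$ Verma modules. So the composite is an isomorphism over $K$, and both maps are isomorphisms. Thus $F_\nu(N)$ is free of finite rank over $U(\hn_-)\otimes R$, which gives (2). Moreover, the submodule generated by $j(N)$ projects isomorphically onto $\Ind N$. It is the graph of the unique extension of $f$.
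\end{proof}

\subsection{Monodromy}
Let $(\mathbf s,x)$ be the tautological point of $G\times\g$. A \emph{monodromy} on $M\in\cD^\Xi$ is an action of $\C[G\times\g]$ by endomorphisms such that \eqref{eq:twisted} holds with $(s,e)$ replaced by $(\mathbf s,x)$. For example, $\II(N)$ has the monodromy
\[
\mathbf s(y)=ys_\Xi y^{-1},\qquad x(y)=\Ad_yx_0 .
\]

\begin{lemma}\label{lem:mon}
Every object of $\cD^\Xi$ has a unique monodromy, and all morphisms respect it.
\end{lemma}
\begin{proof}
Suppose that $M$ has a monodromy, and let $M'\subset M$ be a submodule. Let $(a_j)$ be a basis of a faithful $G$-submodule of $V$, and let $\mathbf s_{jl}$, $x_{jl}$ be the matrix entries of $\mathbf s$, $x$. For $m\in M'$, the series $\sum_jY(a_j,z)\mathbf s_{jl}m=\mathsf M_sY(a_l,z)m$ vanishes in $M/M'$. Lemma \ref{lem:indep} (2) gives $\mathbf s_{jl}m\in M'$, and likewise $x_{jl}m\in M'$. So submodules are stable under the monodromy. Applying this to graphs, we see that morphisms respect monodromies, which includes uniqueness. Finally, every object is a subquotient of a sum of modules $\II(P_\mu)$.
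\end{proof}

Fix $s\in T$ and $H=Z_G(s)^\circ$. Let $\cD^\Xi_s\subset\cD^\Xi$ consist of the objects on which $\mathbf s=s$. It is zero unless $s$ is conjugate to $s_\Xi$, which we now assume. We have
\[
\{y\in G\mid ys_\Xi y^{-1}=s\}=\bigsqcup_wH\dot w ,
\]
where $w$ runs over the cosets in $W_H\backslash W$ with $w(s_\Xi)=s$. Let $\Ind^wN$ be the image of $\Ind N$ under restriction of functions to $H\dot w$.

\begin{proposition}\label{prop:split}
The fiber of $\Ind N$ at $\mathbf s=s$ is $\bigoplus_w\Ind^wN$. Hence $\cD^\Xi_s=\bigoplus_w\cD_s^{\Xi,w}$, where $\cD_s^{\Xi,w}$ has the projective generators $\Ind^wP_\mu$.
\end{proposition}
\begin{proof}
Both $\Ind N$ and $\II(N)$ are $G$-equivariant modules over the coordinate ring of the closed conjugacy class of $s$. For such modules, taking the fiber at $s$ is an $R$-linear equivalence with $Z_G(s)$-modules. So the fiber $X$ of $\Ind N$ is $R$-flat and embeds into the space of functions on $\bigsqcup H\dot w$. Flatness gives $X=\bigcap_\p X_\p$. It therefore suffices to show that each $X_\p$ is stable under the projections to the components.

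For regular $\p$ this is Proposition \ref{prop:ind} (1). Let $\p=(\alpha(x_0))$ with $\alpha\in\Phi_\Xi$. On $H\dot w$, the point $x$ lies in $\lf$, and $\C[\lf]^H$ acts by evaluation at $wx_0$. The stabilizer of $x_0$ modulo $\p$ in $W$ is $\{1,s_\alpha\}$, and $ws_\alpha w^{-1}\in W_H$. So these characters are distinct modulo $\p$ for distinct cosets, and the Chinese remainder theorem gives the projections.

The fibers of the $\Ind P_\mu$ are projective generators of $\cD_s^\Xi$. Summands with different $w$ are torsion-free and have different characters of $\C[\lf]^H$, so there are no morphisms between them.
\end{proof}

Twisting by the automorphism $\dot w$ of $V$ identifies $\cD_s^{\Xi,w}$ with the summand for $s=s_\Xi$ and $w=1$. We therefore assume $s=s_\Xi$, so that $H$ has roots $\Phi_\Xi$, and write $\cD^\circ$ and $\Ind^\circ$ for that summand. The ring $\C[\g]\otimes R$ acts on $\cD^\circ$ through
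\[
\cZ=\C[\lf]\otimes_{\C[\lf]^H}R .
\]

\begin{proposition}\label{prop:equiv}
The functor $M\mapsto M^H$ is an equivalence from the category of $H$-equivariant objects of $\cD^\circ$ to $\cO^\Xi$. It takes $\Ind^\circ N$ to $N$. For a finite-dimensional $H$-module $L$, it takes $L\otimes\Ind^\circ N$ to a module with a Verma flag.
\end{proposition}
\begin{proof}
For a $G$-module $L$, Proposition \ref{prop:split} and Frobenius reciprocity give
\[
(L\otimes\Ind^\circ N)^H=(L\otimes\Ind N)^G.
\]
Every simple $H$-module occurs in a $G$-module, so the last two assertions follow from Proposition \ref{prop:ind} (2).

The functor is exact. If $M\ne0$, take a basis $(m_j)$ of a simple $H$-submodule of $M$ and the dual basis $(a_j)$ of a dual submodule of $V$. Then $\sum_jY(a_j,z)m_j$ is nonzero and $H$-invariant, so $M^H\neq0$. Since $\Hom^H(\Ind^\circ P_\mu,M)=\Hom(P_\mu,M^H)$, the $\Ind^\circ P_\mu$ are finitely generated projective generators. They have the same morphisms as the $P_\mu$, which proves the equivalence.
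\end{proof}

\section{Standard covers}\label{sec:covers}

In this section we use only $H$, $\cZ$, $\eta$ and the order \eqref{eq:order}.

\subsection{Definition}
By Kostant's theorem \cite{Ko}, $\cZ$ is flat over $R$. Each fiber $\operatorname{Spec}\cZ(\q)$ is geometrically integral, and its regular elements form a dense orbit. For $\p=(\alpha(x_0))$ there is just one other orbit, the closed orbit of semisimple elements. For regular $\q$ we have $\cZ_\q=R_\q[H/T]$, so equivariant $\cZ_\q$-modules are the same as $Q$-graded $R_\q$-modules. Let $K_\mu$ be the $\cZ_K$-module of rank one and weight $\mu$.

Every equivariant $\cZ$-module has a natural endomorphism $\theta=\sum_cx^ct_c$, where $(t_c)$ is a basis of $\lf$, acting through $H$, and $(x^c)$ is the dual basis. It acts on $K_\mu$ by $\mu(x_0)$. On $L\otimes M$ it acts by $x\otimes1+1\otimes\theta$.

Let $\cA$ be a $\cZ$-algebra with a compatible rational $H$-action and enough invariant idempotents, and let $\iota\in\cA$ be an invariant idempotent. Let $\cC$ be the category of $H$-equivariant right $\cA$-modules. The exact functor $\Gamma M=M\iota$ takes $\cC$ to equivariant $\cZ$-modules and commutes with $L\otimes-$. We write $\cC_\q$ for the subcategory of $R_\q$-modules.

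\begin{definition}
The pair $(\cA,\iota)$ is a \emph{standard cover} if $\cC$ has $R$-flat objects $\Delta_\mu$ $(\mu\in Q)$ with the following properties.
\begin{enumerate}
\item[(S1)] There are finitely generated projective generators $\cP_\mu\twoheadrightarrow\Delta_\mu$ whose kernels have finite filtrations by $\Delta_\nu$ with $\nu\prec\mu$. The modules $\Hom(\cP_\mu,\Delta_\nu)$ are free of finite rank over $R$.
\item[(S2)] Over $K$, the functor $\Gamma$ is an equivalence and takes $\Delta_\mu$ to $K_\mu$.
\item[(S3)] For every prime $\q$, no nonzero subobject of $\Delta_\mu(\q)$ is killed by $\Gamma$.
\item[(S4)] For every $\p$, the $\cZ(\p)$-module $\Gamma\Delta_\mu(\p)$ is torsion-free.
\end{enumerate}
\end{definition}

Call an object \emph{flagged} if it has a finite filtration by the $\Delta_\mu$, and call these $\mu$ its weights. We note the usual consequences of (S1) and (S2), which also hold over $R_\p$. We have $\End\Delta_\mu=R$, and $\Ext^1(\Delta_\mu,\Delta_\nu)=0$ unless $\nu\prec\mu$. So flags can be arranged with the larger weights on top, and summands of flagged objects are flagged. In particular, finitely generated projectives are flagged. A flagged object $X$ is a quotient of a projective with flagged kernel, so it is projective if and only if $\Ext^1(X,\Delta_\nu)=0$ for all $\nu$. The object $\Delta_0$ is projective. The multiplicity spaces $\Hom(L\otimes\iota\cA,\Delta_\mu)$ of $\Gamma\Delta_\mu$ are free of finite rank. Finally, extensions by $\Delta_\nu\otimes K$ split, so that
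\begin{equation}\label{eq:ext}
\Ext^1(X,\Delta_\nu)=\Hom(X,\Delta_\nu\otimes K/R)\big/\Hom(X,\Delta_\nu\otimes K).
\end{equation}

\begin{lemma}\label{lem:ff}
Assume \textup{(S1)--(S3)}, and work over $R'=R$ or $R_\p$. Let $X$ be any object, $Y$ a flagged object and $C$ an $R'$-module. Then
\[
\Hom(X,Y\otimes C)\to\Hom(\Gamma X,\Gamma Y\otimes C)
\]
is injective. It is bijective for $C=R'$.
\end{lemma}
\begin{proof}
A finitely generated submodule of $C$ is filtered by submodules of residue fields. By flatness and (S3), no nonzero subobject of $Y\otimes C$ is killed by $\Gamma$. This gives injectivity. By (S2), a map $\Gamma X\to\Gamma Y$ comes from a map $X\to Y\otimes K$. Its composite with $Y\otimes K\to Y\otimes K/R'$ is killed by $\Gamma$ and hence zero.
\end{proof}

In particular, $\theta$ lifts to a natural endomorphism of flagged objects.

\subsection{Codimension one}
Let $(\cA,\iota)$ and $(\cA',\iota')$ be standard covers. We use primes for the data of the second.

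\begin{lemma}\label{lem:std}
$\Gamma\Delta_\mu\simeq\Gamma'\Delta'_\mu$ for all $\mu$.
\end{lemma}
\begin{proof}
Regard $M=\Gamma\Delta_\mu$ and $M'=\Gamma'\Delta_\mu'$ as submodules of $K_\mu$. The ideal $\mathfrak P=\p\cZ$ is prime, and $\cZ_{\mathfrak P}$ is a discrete valuation ring whose uniformizer generates $\p$. By (S4), $M_{\mathfrak P}/\p M_{\mathfrak P}\ne0$, so $M_{\mathfrak P}$ is free of rank one. Again by (S4), elements outside $\mathfrak P$ act injectively on $K_\mu/M_\p$, so $M_\p=K_\mu\cap M_{\mathfrak P}$. The same holds for $M'$. Hence $M'_\p=\p^{a_\p}M_\p$ for some $a_\p\in\Z$. Comparing one multiplicity space shows that almost all $a_\p$ vanish. Since $R$ is factorial and $M=\bigcap_\p M_\p$, $M'=\bigcap_\p M'_\p$, we get $M'=cM$ with $c\in K^\times$.
\end{proof}

\begin{lemma}\label{lem:codim1}
For each $\p$ there is an equivalence $\Psi_\p\colon\cC_\p\to\cC'_\p$ with $\Gamma'\Psi_\p\simeq\Gamma$.
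\end{lemma}
\begin{proof}
We work over $R_\p$. By Lemma \ref{lem:ff}, it suffices to find flagged projective generators of $\cC_\p$ whose images under $\Gamma$ do not depend on the cover.

If $\p$ is regular, every equivariant $\cZ_\p$-module is the sum of its weight components. By Lemma \ref{lem:ff}, so is $\cP_\mu$. Hence the $\Delta_\mu$ are projective generators, and Lemma \ref{lem:std} applies.

Let $\p=(\alpha(x_0))$, with the sign of $\alpha$ chosen so that $0<(\eta,\alpha^\vee)<1$. The endomorphism $\theta$ splits each flagged object according to the classes of its weights in $Q/\Z\alpha$. Within a class, $\prec$ is a total order. In terms of $n=(\mu,\alpha^\vee)$ it reads
\[
0\prec2\prec-2\prec4\prec\cdots\qquad\text{or}\qquad 1\prec-1\prec3\prec-3\prec\cdots .
\]
So $\Delta_\mu$ is projective for $n=0,1$.

We claim that $\Ext^1(\Delta_\alpha,\Delta_0)$ has length at most one. By \eqref{eq:ext} and Lemma \ref{lem:ff}, it embeds into $\Hom(\Gamma\Delta_\alpha,\Gamma\Delta_0\otimes K/R_\p)$. Morphisms commute with $\theta$, so this module is killed by $\alpha(x_0)$. It therefore equals $\Hom(\Gamma\Delta_\alpha(\p),\Gamma\Delta_0(\p))$. Both modules are torsion-free of rank one on a variety with a dense orbit, and the claim follows.

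Let $X$ be the summand of $\lf\otimes\Delta_0$ for the class $\Z\alpha$. Its weights are $0$ (with multiplicity $r=\dim\h$), $\alpha$ and $-\alpha$. Let $\Pi\subset X$ be its intersection with the components of weights $0$ and $\alpha$ of $X\otimes K$. Then $X/\Pi=\Delta_{-\alpha}$, and $\Pi$ is an extension of $\Delta_\alpha$ by $\Delta_0^{r}$. If this extension split, $\theta^2$ would vanish on $X(\p)$. But $\Gamma X(\p)$ is the generalized kernel of $\ad x$ on $\lf\otimes\Gamma\Delta_0(\p)$. On the dense orbit, the nilpotent part of $x$ is a root vector in the centralizer of its semisimple part, so $(\ad x)^2\ne0$ on this kernel. Thus the extension does not split. By the claim, $\Ext^1(\Pi,\Delta_0)=0$. The groups $\Ext^1(\Pi,\Delta_\nu)$ with $\nu\neq0$ vanish because of the order. Hence $\Pi$ is projective. By its definition and Lemma \ref{lem:std}, $\Gamma\Pi$ does not depend on the cover.

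Now let $L[\mu]$ denote the simple $H$-module with extremal weight $\mu$. Depending on $n=(\mu,\alpha^\vee)$, consider the projective object
\[
L[\mu]\otimes\Delta_0\quad(n\le0),\qquad \Delta_\mu\quad(n=1),\qquad L[\mu-\alpha]\otimes\Pi\quad(n\ge2).
\]
Its weights in $\mu+\Z\alpha$ have $\alpha^\vee$-values in $[n,-n]$, $\{1\}$ and $[2-n,n]$, respectively. In each case $\mu$ is the largest of them, so the object surjects onto $\Delta_\mu$. These objects are therefore generators of the required kind.
\end{proof}

\subsection{Uniqueness}

\begin{theorem}\label{thm:unique}
The functors $\Gamma$ and $\Gamma'$ identify the finitely generated projective objects of $\cC$ and $\cC'$ with the same full subcategory of equivariant $\cZ$-modules. If $\cA'$ is unital, then $\cA$ is Morita equivalent to $\cA'$, compatibly with $\cZ$, with $H$ and with the weights of projective objects.
\end{theorem}
\begin{proof}
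Fix the isomorphisms of Lemma \ref{lem:std}. Say that flagged objects $X\in\cC$ and $X'\in\cC'$ are \emph{matched} if we are given $\Gamma X\simeq\Gamma'X'$. Lemma \ref{lem:ff} then gives maps $\Psi_\p X_\p\to X'_\p$ and $\Psi_\p^{-1}X'_\p\to X_\p$ lifting this isomorphism, and shows that they are inverse to each other. This applies to $\Delta_\nu$ and $\Delta'_\nu$ too. Hence, for $C=K/R_\p$,
\begin{equation}\label{eq:same}
\Hom(X,\Delta_\nu\otimes C)=\Hom(X',\Delta'_\nu\otimes C)\quad\text{inside}\quad\Hom(\Gamma X,\Gamma\Delta_\nu\otimes C).
\end{equation}

We show that \eqref{eq:same} also holds for $C=K/R$. Consider the exact sequence
\[
0\to K/R\to\bigoplus_\p K/R_\p\to C_2\to0 .
\]
A map $\phi\colon X\to\Delta_\nu\otimes K/R$ has finitely many nonzero components $\phi_\p$. They correspond to a map $\phi'\colon X'\to\Delta'_\nu\otimes\bigoplus_\p K/R_\p$. The composite of $\phi'$ with the projection to $\Delta'_\nu\otimes C_2$ is killed by $\Gamma'$, so it is zero by Lemma \ref{lem:ff}. Thus $\phi'$ takes values in $\Delta'_\nu\otimes K/R$. The converse is symmetric.

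By \eqref{eq:ext} and (S2), we obtain $\Ext^1(X,\Delta_\nu)\simeq\Ext^1(X',\Delta'_\nu)$. Corresponding extensions are again matched, since they are pullbacks along $\phi$ and $\phi'$. By induction on the length of a flag, every flagged object of either category is matched with one of the other. The isomorphism of $\Ext^1$ groups shows that $X$ is projective if and only if $X'$ is. This proves the first assertion.

If $\cA'$ is unital, let $\cP\in\cC$ be matched with $\cA'\in\cC'$. Every finitely generated projective of $\cC'$ is a summand of some $L\otimes\cA'$. So every $\cP_\mu$ is a summand of some $L\otimes\cP$, and $\cP$ is a finitely generated projective generator of $\Mod(\cA)$. The multiplicity spaces of the $H$-module $\End_\cA(\cP)$ are $\Hom_\cC(L\otimes\cP,\cP)$. By Lemma \ref{lem:ff}, $\Gamma$ and $\Gamma'$ therefore give an isomorphism $\End_\cA(\cP)\simeq\cA'$ of equivariant $\cZ$-algebras.
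\end{proof}

\section{Two standard covers}\label{sec:two}

\subsection{Feigin--Tipunin algebra}
Set
\[
\cA=\bigoplus_{\mu,\nu}\Hom_V(\Ind^\circ P_\mu,\Ind^\circ P_\nu),
\]
and let $\iota$ be the identity of $\Ind^\circ P_0$, where $P_0=M_0$. Then $\cD^\circ\simeq\Mod(\cA)$ and $\Gamma M=\Hom_{\hg}(M_0,M)$. By Proposition \ref{prop:equiv}, $\cC\simeq\cO^\Xi$. We set $\Delta_\mu=\Ind^\circ M_\mu$.

\begin{proposition}\label{prop:voa}
$(\cA,\iota)$ is a standard cover.
\end{proposition}
\begin{proof}
Property (S1) is (O1), and (S2) follows from (O2) and Proposition \ref{prop:ind} (1). Every nonzero submodule of a Verma module over $k(\q)$ contains a Verma module. So every nonzero subobject of $\Delta_\mu(\q)$ contains some $\Delta_\nu(\q)$ after localization at $\q$. Since $\Gamma\Delta_\nu$ is a nonzero free $R$-module, (S3) holds.

Property (S4) is automatic for regular $\p$. Let $\p=(\alpha(x_0))$, and let $I\subset\cZ(\p)$ be the ideal of the closed orbit. We work over $R_\p$. Suppose that $\Gamma\Delta_\mu(\p)$ has torsion. The torsion submodule is equivariant, hence supported on the closed orbit. So the subobject of $\Delta_\mu(\p)$ killed by $I$ is nonzero, and it contains some $\Delta_\nu(\p)$.

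We show that if $I$ kills $\Delta_\nu(\p)$, then $X=L\otimes\Delta_\nu$ is a direct sum of standard objects for every $L$. The object $X$ is flagged by Proposition \ref{prop:equiv}. On the closed orbit, $x$ is semisimple, so $\theta$ is diagonalizable on $\Gamma X(\p)$. Consider the summand of $\Gamma X$ for a class $\kappa+\Z\alpha$. It is preserved by the operator
\[
\bigl(\theta-\kappa(x_0)\bigr)/\alpha(x_0),
\]
which acts on $K_{\kappa+j\alpha}$ by the integer $j$. So $\Gamma X$ is the sum of its weight components. By Lemma \ref{lem:ff}, so is $X$, as claimed.

Taking $L$ with weight $-\nu$, we see that $\Delta_0$ is a summand of $X$, so $I$ kills $\Delta_0(\p)$. Applying the same statement to $\Delta_0$, we see that every $\Delta_\kappa$ is a summand of some $L\otimes\Delta_0$ and thus projective. Then $\Hom(\Delta_\kappa,\Delta_0(\p))$ is a quotient of $\Hom(\Delta_\kappa,\Delta_0)$, which is zero for $\kappa\ne0$. So $M_0(\p)$ is simple, contrary to (O2).
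\end{proof}

\subsection{Noncommutative Springer resolution}\label{sec:BM}
Let $\widetilde\lf\to\lf$ be the Grothendieck--Springer resolution. Let $i\colon\widetilde\cN\hookrightarrow\widetilde\lf$ be the fiber of $\widetilde\lf\to\h$ over $0$, which resolves the nilpotent cone $\cN$. We choose the positive roots of $H$ so that $\eta$ lies in the base alcove of $W_H\ltimes Q$. Then the Bruhat order on $(W_H\ltimes Q)/W_H=Q$ is \eqref{eq:order}.

We use the following results of \cite[\S\S1.3--1.5, \S2]{BM}, see also \cite{BR}. They are stated there for semisimple simply connected groups. We apply them to $[\lf,\lf]$ and carry the center along.
\begin{enumerate}
\item[(B1)] The braid group of $W_H\ltimes Q$, with generators $\sT_w$, acts on the derived categories of coherent sheaves on $\widetilde\lf$ and $\widetilde\cN$, equivariant or not, compatibly with $i_*$ and $i^*$. The action is linear over $\C[\lf]$ and $\mathrm{Rep}(H)$. Translation by a dominant weight $\mu$ acts by $\otimes\,\cO(\mu)$. For $w\in W_H$, the functor $\sT_w$ fixes $\cO$ and acts as $w$ over the regular semisimple locus.
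\item[(B2)] For each simple affine reflection $r$ there is a self-adjoint functor $\cR_r$ on $\widetilde\lf$, linear in the same sense, with distinguished triangles $\mathrm{Id}\to\cR_r\to\sT_r$ and $\sT_r^{-1}\to\cR_r\to\mathrm{Id}$.
\item[(B3)] A suitable finite direct sum $\cE$ of objects $\cR_{r_1}\cdots\cR_{r_n}\cO$, including $\cO$, is a tilting vector bundle. The functor $R\Hom(\cE,-)$ is a derived equivalence with modules over $A_H=\End\cE$, equivariant or not. The functors $\cR_r$, and $\sT_\omega$ for $\omega$ of length zero, are exact on $A_H$-modules.
\end{enumerate}
Up to Morita equivalence over $\C[\lf]$, the algebra $A_H$ is canonically attached to $\lf$. Set $A_{H,e}=A_H\otimes_{\C[\lf]}\C_e$ and $\cA'=A_H\otimes_{\C[\h]}R$. Let $\iota'$ be the projection to the summand $\cO$.

\begin{proposition}\label{prop:coh}
$(\cA',\iota')$ is a standard cover.
\end{proposition}
\begin{proof}
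For $w(0)=\mu$, set $\nabla_\mu=\sT_w\cO$ and $\overline\nabla_\mu=i_*i^*\nabla_\mu$. By (B1) these depend only on $\mu$. They are the costandard objects of \cite{MR}, up to conventions. We have $\sT_r\nabla_\mu=\nabla_{r\mu}$ if $rw>w$, and $\sT_r^{-1}\nabla_\mu=\nabla_{r\mu}$ otherwise. By (B2), $\cR_r\nabla_\mu$ is an extension of $\nabla_\mu$ and $\nabla_{r\mu}$, with the larger one on top. The same holds for $\overline\nabla_\mu$.

The object $\nabla_\mu$ is obtained from $\cO(\mu^+)$ by the finite braid group, where $\mu^+\in W_H\mu$ is dominant. That group fixes $\cO$. So, as $\C[\lf]$-modules,
\[
R\Gamma(\overline\nabla_\mu)\simeq R\Gamma(\widetilde\cN,\cO(\mu^+)).
\]
The right-hand side is concentrated in degree zero \cite{Br} and is torsion-free over $\C[\cN]$. By adjunction,
\[
R\Hom(\cR_{r_1}\cdots\cR_{r_n}\cO,\overline\nabla_\mu)\simeq R\Gamma(\cR_{r_n}\cdots\cR_{r_1}\overline\nabla_\mu)
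\]
is an iterated extension of such modules. Set $\Delta'_\mu=R\Hom(\cE,\nabla_\mu)\otimes_{\C[\h]}R$. We have shown that $\Delta'_\mu\otimes^L_R\C$ is a torsion-free $\C[\cN]$-module in degree zero. The multiplicity spaces of $\Delta_\mu'$ are perfect complexes over $R$, so they are free modules of finite rank in degree zero.

Take $f\in\C[\lf]$ which vanishes on the non-regular elements but not on $\cN$. It acts injectively on $\Delta'_\mu/\m\Delta_\mu'$. So its restriction to any finite sum of isotypic components is a split injection of $R$-modules, and $f$ acts injectively on every $\Delta'_\mu(\q)$. The torsion submodule of $\Delta'_\mu(\q)$ is equivariant, hence supported on non-regular elements, hence zero. This gives (S4). Over the regular elements, $\cA'$ is the endomorphism algebra of a vector bundle and $\iota'$ is a full idempotent. This gives (S3). Together with (B1), it also gives (S2).

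For (S1), take a reduced expression $r_1\cdots r_n\omega$ of the shortest $w$ with $w(0)=\mu$, and set $\cP'_\mu=\cR_{r_1}\cdots\cR_{r_n}\sT_\omega\cO$. It is projective, since these functors have exact right adjoints. It has the required filtration by the subword property. The triangulated category generated by the $\cP'_\mu$ contains all $\nabla_\mu$. By (B2) it is stable under the braid group, so it contains all line bundles $\cO(\mu)$. The right orthogonal of these in the equivariant category is zero. Hence the $\cP'_\mu$ are generators.
\end{proof}

The proof applies unchanged to $\widetilde G$ and the lattice $P$, which we use in \S\ref{sec:simple}.

\section{Main results for $\FT(\g)$}\label{sec:main}

\subsection{Twisted modules}
Theorem \ref{thm:unique} and Propositions \ref{prop:voa} and \ref{prop:coh} give the following.

\begin{theorem}\label{thm:family}
There is a $\cZ$-linear and $H$-equivariant equivalence
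\[
\cD^\circ\simeq\Mod(A_H\otimes_{\C[\h]}R).
\]
It induces an equivalence of $\cO^\Xi$ with the category of $H$-equivariant modules, which preserves the weights of projective objects.
\end{theorem}

\begin{theorem}\label{thm:A}
Let $g=s\exp(2\pi ie)\in G$ and $H=Z_G(s)^\circ$. Then
\[
\cO_g\simeq\Mod(A_{H,e})^{\oplus n_p[W:W_H]},
\]
and $\cO_g$ has $n_p\dim H^\bullet(\mathcal B^g)$ simple objects.
\end{theorem}
\begin{proof}
We may assume $s\in T$. Let $M\in\cO_g$. Its finitely generated $\hg$-submodules have finite filtrations by highest weight modules. So $M$ is bigraded by the generalized eigenspaces of $\h$ and $L_0$. We let $(h,\tau)\in R$ act by the nilpotent part of $h\in\h$. The fields $Y(a,z)$ are then $R$-linear and homogeneous, and $M=\bigoplus_\Xi M^\Xi$ with $M^\Xi\in\cD^\Xi$. By \eqref{eq:twisted} and Lemma \ref{lem:mon}, the monodromy of $M^\Xi$ is $(\mathbf s,x)=(s,e)$.

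Conversely, an object of $\cD^\Xi$ with this monodromy is killed by $\m^j$ for some $j$, since $e$ is nilpotent and the ideal of $R$ generated by invariants of positive degree has finite codimension. It is therefore an object of $\cO_g$.

By Proposition \ref{prop:split}, $\cO_g$ is thus a direct sum over pairs $(\Xi,W_Hw)$ with $w(s_\Xi)=s$. The map $\Xi\mapsto s_\Xi$ is a surjection $\h/Q\to T$ with kernel $\Lambda/Q$. So there are $n_p[W:W_H]$ such pairs. Consider one of them. After twisting by $\dot w$, which replaces $(H,e)$ by a conjugate pair, the summand consists of the objects of $\cD^\circ$ on which $x=e$. By Theorem \ref{thm:family}, this category is $\Mod(A_{H,e})$.

By (B3), the Grothendieck group of $A_{H,e}$ is that of coherent sheaves on the Springer fiber $\mathcal B_e^H$ of $H$. Its rank is $\dim H^\bullet(\mathcal B^H_e)$ \cite{DLP}. Finally, $\mathcal B^g$ is a disjoint union of $[W:W_H]$ copies of $\mathcal B_e^H$.
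\end{proof}

\subsection{Logarithmic Kazhdan--Lusztig correspondence}

\begin{theorem}\label{thm:B}
We have $\cO_1=\bigoplus_{\Xi\in\Lambda/Q}\cO_1^\Xi$, where $\cO_1^\Xi$ consists of the modules with weights in $\Xi$. Let $q$ be a root of unity whose order is a prime greater than the Coxeter number. Then each $\cO_1^\Xi$ is equivalent to the principal block of $u_q(\g)$.
\end{theorem}
\begin{proof}
By the proof of Theorem \ref{thm:A}, we have this decomposition and $\cO_1^\Xi\simeq\Mod(A_{G,0})$. It remains to identify $A_{G,0}$, which is a known consequence of \cite{BM,AJS}. We recall the argument.

The algebra $A_{G,0}$ is defined over a finite localization of $\Z$. In large characteristic, its reduction is Morita equivalent to the principal block of the restricted enveloping algebra \cite[\S1.6]{BM}. By \cite[Introduction]{AJS}, there is a finite $\Z$-algebra $\mathsf B$ whose reductions in large characteristic have the same property, and such that $\mathsf B\otimes\C$ is Morita equivalent to the principal block of $u_q(\g)$. The basic algebras of $A_{G,0}$ and $\mathsf B$ can be defined over a finite localization of a ring of algebraic integers, compatibly with reduction. The scheme of isomorphisms between them is of finite type and has points in infinitely many characteristics. So it has a complex point.
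\end{proof}

\subsection{Simple modules}\label{sec:simple}

\begin{theorem}\label{thm:C}
For $\lambda\in\Lambda$, exactly one simple object $\cX(\lambda)$ of $\cO_1$ contains $L_k(\lambda)$, and every simple object is of this form. With the notation \eqref{eq:box},
\[
\cX(\lambda)\simeq\bigoplus_{\nu\in P_+\cap(\nu_\lambda+Q)}L(\nu)\otimes L_k\bigl(\lambda+w_\lambda(\nu-\nu_\lambda)\bigr)
\]
as $(\widetilde G,V^k(\g))$-bimodules.
\end{theorem}
\begin{proof}
Fix $\Xi\subset\Lambda$, so that $H=G$, and consider $\widetilde G$-equivariant $\cA'$-modules. A simple one is killed by $\m$, by Nakayama's lemma. Its support is then a closed invariant subset of $\cN$ and contains $0$, so it is a module over $A_{G,0}$. Since $\widetilde G$ is connected and simply connected, each simple $A_{G,0}$-module $S$ has a unique equivariant structure. Hence the simple equivariant modules are the $L(\nu)^*\otimes S$ with $\nu\in P_+$, and they are pairwise non-isomorphic. If $\cP_S$ is the projective cover of $S$, that of $L(\nu)^*\otimes S$ is $L(\nu)^*\otimes\cP_S$.

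On the other hand, by (S1) the simple equivariant modules are the tops of the $\Delta'_\mu$ with $\mu\in P$. We obtain a bijection $(S,\nu)\mapsto\mu(S,\nu)$ onto $P$, where $\mu(S,\nu)$ is the largest weight of $L(\nu)^*\otimes\cP_S$.

We compute this bijection. By \eqref{eq:order}, if $\mu'\prec\mu$ then $\eta-\mu'$ is shorter than $\eta-\mu$ and lies in the convex hull of $W(\eta-\mu)$. Write $\eta-\mu(S,0)=w\beta$ with $\beta$ dominant, and let $\Sigma$ be the set of $\eta-\mu'$ for the weights $\mu'$ of $\cP_S$. The corresponding set for $L(\nu)^*\otimes\cP_S$ is $\Sigma+\wt L(\nu)$. It lies in the convex hull of $W(\beta+\nu)$ and contains $w(\beta+\nu)$. This is therefore its longest element, and
\[
\eta-\mu(S,\nu)=w(\beta+\nu).
\]
So the sets $w(\beta+P_+)$, as $S$ varies, partition $\eta+P$. Write $\beta=\beta_0+\nu_0$ with $\nu_0\in P_+$ and $0<(\beta_0,\alpha_i^\vee)<1$. The member of the partition containing $w\beta_0$ must be $w(\beta_0+P_+)$. It contains $w\beta$, so $\nu_0=0$.

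Let $\cX$ be the simple $V$-module corresponding to $S$ under Theorem \ref{thm:family}. It inherits a $\widetilde G$-action. The multiplicity space $(L(\nu)^*\otimes\cX)^{\widetilde G}$ vanishes unless the center of $\widetilde G$ acts trivially on $L(\nu)^*\otimes S$, that is, unless $\mu=\mu(S,\nu)\in Q$. In that case, by Proposition \ref{prop:equiv}, it is the simple module $L_k(\lambda)$ with $\lambda=\lambda_0-\mu$. Since
\[
\lambda+(1-\varepsilon)\rho=\eta-\mu=w(\beta+\nu),
\]
we have $(w_\lambda,\nu_\lambda,\beta_\lambda)=(w,\nu,\beta)$. Every $\lambda\in\Xi$ arises from exactly one pair $(S,\nu)$, and the theorem follows.
\end{proof}

\end{document}
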